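\documentclass[11pt,a4paper,twoside]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{Def}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\pf}{\noindent{\bf Proof~}}
\newcommand{\qed}{\hfill $\Box$\bigskip}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\X}{\mathfrak X}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{\vspace*{-2cm}\bf Two-generator subgroups and the rank of profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A profinite group $G$ is said to have \emph{finite rank} if, for some $r$, each closed subgroup of $G$ can be topologically generated by $r$ elements; the least such $r$ is denoted by $\rk(G)$. By the work of Lazard \cite{lazard} and of Lubotzky and Mann \cite{lm}, the pro-$p$-groups of finite rank are exactly the $p$-adic analytic ones. This paper is concerned with the possibility of recognizing finite rank by looking at two elements at a time. Subgroups of compact groups will always be closed, and generation will be understood in the topological sense.

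When the two-generator subgroups obey a \emph{uniform} bound, the situation is well understood. Shalev \cite{shalev} proved that a finitely generated pro-$p$-group of infinite rank involves all the wreath products $C_p\wr C_{p^n}$, so that the ranks of its two-generator subgroups are unbounded. Wilson \cite{wilson1} obtained a theorem of the same kind for residually finite groups. Shalev then asked whether uniformity can be dispensed with, that is, whether a finitely generated pro-$p$-group of infinite rank must involve the single two-generator group $C_p\wr\mathbb Z_p$ (Problem 12.94 of \cite{kourovka}). Jaikin-Zapirain and Klopsch \cite{jk} showed that it need not. Their examples rule out this particular test group, and leave undecided whether \emph{some} two-generator section always witnesses infinite rank.

\bigskip

{\bf Question 1} \emph{Let $G$ be a finitely generated pro-$p$-group all of whose two-generator subgroups are $p$-adic analytic. Is $G$ $p$-adic analytic?}

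\bigskip

This is what is left of Shalev's problem after \cite{jk}. The formulation is ours and, as far as we know, the question has remained open. The answer is affirmative, even under a weaker hypothesis.

\bigskip

{\bf Theorem A} \emph{Let $G$ be a finitely generated pro-$p$-group. Assume that, for each $h\in G$, the elements $g$ such that $\gen{g,h}$ has finite rank form a set of positive Haar measure. Then $G$ has finite rank.}

\bigskip

Thus a finitely generated pro-$p$-group of infinite rank contains an element $h$ such that $\gen{g,h}$ has infinite rank for almost every $g$. Rank makes sense for every profinite group, and this leads to a more general problem.

\bigskip

{\bf Question 2} \emph{Does every finitely generated profinite group of infinite rank have a two-generator subgroup of infinite rank?}

\bigskip

Here one has to control infinitely many primes at once, as well as the non-abelian composition factors. Our main result gives a complete answer.

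\bigskip

{\bf Theorem B} \emph{A finitely generated profinite group has finite rank if and only if each of its two-generator subgroups has finite rank.}

\bigskip

Finite generation cannot be omitted, as an infinite cartesian power of $\mathbb Z_p$ shows, and two generators obviously cannot be replaced by one. Nor is it enough to test a dense set of pairs. Indeed Golod \cite{golod} constructed an infinite three-generator residually finite $p$-group whose two-generator subgroups are finite, and its pro-$p$ completion has infinite rank, since it is not virtually torsion-free. The same group shows that compactness cannot be replaced by residual finiteness in the following application.

\bigskip

{\bf Theorem C} \emph{Let $G$ be a compact Hausdorff group in which any two elements generate a nilpotent-by-finite subgroup. Then every finitely generated subgroup of $G$ is nilpotent-by-finite.}

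\bigskip

The usual way of treating non-uniform conditions on a pro-$p$-group goes back to Wilson and Zelmanov \cite{wz}: one finds a coset identity, and deduces that the associated Lie algebra is nilpotent (see \cite{ks} for a recent application of Lie methods of this kind). Our hypothesis yields no coset identity, as one sees from the congruence subgroups of $\mathrm{SL}_2(\mathbb Z_p)$. We use instead the idea on which Casolo and Puglisi base their study of unipotent automorphisms \cite{cp}: if a group acts with bounded exponent on the elementary abelian sections of a $p$-group, then suitable powers give rise to a powerful subgroup, and these powers generate a subgroup of finite index by Zelmanov's work. In \cite{cp} unipotence is assumed, whereas here it has to be proved. To this end we fix $h$, move $g$ inside a coset of an abelian section, and show that the resulting supply of derivations is incompatible with the Noetherian property of $\Fp[[\gen{g,h}]]$, unless $h$ acts with bounded order.

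We finally point out that Theorem A does not depend on the classification of finite simple groups, while Theorems B and C do, through \cite{lucchini} and \cite{wilson0}.

\section{Groups with a two-generator condition}

We write $d(G)$ for the minimal number of generators of $G$, and $G^k$ for the subgroup generated by the $k$-th powers. The rank of a profinite group is the supremum of the ranks of its finite quotients, and $\rk(G)\leq \rk(N)+\rk(G/N)$ when $N$ is normal. Modules are right modules, and all actions, homomorphisms and derivations of profinite groups are continuous. The proofs rest on the following known results.

\begin{thm}\label{known}
\begin{enumerate}
\item {\rm (Wilson \cite{wilson0}, Zelmanov \cite{zelmanov})} A finitely generated periodic profinite group is finite.
\item {\rm (Lazard \cite{lazard}; see also Chapter 7 of \cite{an})} If the profinite group $\Gamma$ has an open pro-$p$-subgroup of finite rank, then $\Fp[[\Gamma]]$ is left and right Noetherian.
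\item {\rm (Lubotzky and Mann \cite{lm}; see Chapter 3 of \cite{an})} A $d$-generator powerful pro-$p$-group has rank at most $d$ and is a product of $d$ procyclic subgroups. A pro-$p$-group of rank $r$ has a powerful normal subgroup of index $p^k$, where $k$ is bounded in terms of $r$ alone.
\item {\rm (Wilson \cite{wilson1})} The nilpotency class of a finite $d$-generator $n$-Engel group is bounded in terms of $d$ and $n$.
\end{enumerate}
\end{thm}

We also record two standard facts about groups of finite rank.

\begin{lemma}\label{structure} Let $\Gamma$ be a profinite group of finite rank.
\begin{enumerate}
\item $\Gamma$ has an open normal subgroup $T$ such that $T'$ is pro-nilpotent.
\item For every prime $p$, the group $\Gamma/O_{p'}(\Gamma)$ has an open pro-$p$-subgroup.
\end{enumerate}
\end{lemma}

\pf By Theorem 8.4.1 of \cite{wilson}, $\Gamma$ has an open normal prosolvable subgroup $N$. The chief factors of the finite quotients of $N$ have dimension at most $\rk(\Gamma)$. By Mal'cev's theorem on solvable linear groups (see \S 15.1 of \cite{robinson}) there is $k$ such that the group induced by $N$ on any of them has an abelian subgroup of index at most $k$. The intersection $T$ of the open subgroups of index at most $k$ in $N$ is open and normal in $\Gamma$. Since $T'$ centralizes all these chief factors, it is pro-nilpotent.

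For the second claim assume $O_{p'}(\Gamma)=1$. Then $T'$ is a pro-$p$-group, so $T$ has a normal Sylow $p$-subgroup $P$ with an abelian complement $Q$. As $C_Q(P)\leq O_{p'}(T)=1$, the group $Q$ acts faithfully on the finite group $P/\Phi(P)$. Hence $P$ is open. \qed

\begin{Def} A \emph{$p$-section} of the profinite group $G$ is an elementary abelian $p$-group $A/B$, where $B\leq A$ are open normal subgroups of $G$. The intersection of the centralizers in $G$ of all the $p$-sections is denoted by $D_p(G)$.
\end{Def}

The following remark will be used repeatedly. If $Y$ is an elementary abelian normal $p$-subgroup of $X$, and the automorphism $c$ centralizes $Y$ and $X/Y$, then $c^p=1$, because $[x,c^p]=[x,c]^p$ for all $x\in X$.

The next lemma is the form in which we need the argument of Casolo and Puglisi (Lemmas 2.5 and 2.7 of \cite{cp}). Powerful subgroups were used in a related way, for Engel groups, by Abdollahi and Traustason \cite{at}.

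\begin{lemma}\label{powerful} Let $G$ be a pro-$p$-group and $K_0$ a normal subgroup of $G$ contained in $D_p(G)$. Put $K_{j+1}=K_j^p$. Then $K_3$ is powerful.
\end{lemma}

\pf Set $K=K_3$, choose an open normal subgroup $N$ of $G$, and let $X=KN/\gamma_3(K)K^{p^2}N$. The four factors of the series
$$X\geq X'X^p\geq X'\geq (X')^p\geq 1$$
are $p$-sections of $G$, so they are centralized by $K_0$. Applying the above remark three times, we see that $K$ centralizes $X$. Thus $K'\leq\gamma_3(K)K^{p^2}N$ for every $N$. The second and third terms of the lower central series of the pro-$p$-group $K/K^{p^2}$ therefore coincide, and $K'\leq K^{p^2}$. \qed

Our task is now to show that every element has a power in $D_p(G)$. We begin by describing, in the manner of Fox's free calculus, what happens to the relations between two elements when one of them is moved.

Let $\Gamma=\gen{g,h}$ be a profinite group, $F$ the free profinite group on $x,y$, and $R$ the kernel of the map $F\to\Gamma$ given by $x\mapsto g$, $y\mapsto h$. Let $V$ be a finite $\Fp\Gamma$-module. A \emph{derivation} into $V$ is a map satisfying $\delta(ab)=\delta(a)b+\delta(b)$. For each $v\in V$ there is a unique derivation $\delta_v:F\to V$ with $\delta_v(x)=v$ and $\delta_v(y)=0$, and it depends linearly on $v$. Its restriction to $R$ is a homomorphism, and $\delta_v(\rho^a)=\delta_v(\rho)a$ for $\rho\in R$, $a\in F$. Hence
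$$R_v=\delta_v(R)$$
is a submodule of $V$, and $R_{v+w}\leq R_v+R_w$. The formation of $R_v$ is compatible with passing to submodules and to quotients.

\begin{Def} The finite module $V$ is \emph{flexible} (for the pair $g,h$) if $R_v=0$ for all $v\in V$. Equivalently, for each $v\in V$ there is a derivation $\delta:\Gamma\to V$ such that $\delta(g)=v$ and $\delta(h)=0$.
\end{Def}

\begin{lemma}\label{linear} With the above notation the following hold.
\begin{enumerate}
\item If $\Gamma\leq G$, $V=A/B$ is a $p$-section of $G$ and $v=aB\in V$, then $\dim R_v\leq\rk\gen{ga,h}$.
\item If $V$ is flexible and $H^1(\Gamma,V)=0$, then $h$ centralizes $V$.
\item If $C_V(K)=0$ for some normal $p'$-subgroup $K$ of $\Gamma$, then $H^1(\Gamma,V)=0$.
\end{enumerate}
\end{lemma}

\pf The map $w\mapsto w(g,h)\delta_v(w)$ is a homomorphism from $F$ to $G/B$ sending $x$ to $gaB$ and $y$ to $hB$. The image of $R$ is $R_v$, which is therefore a subgroup of $\gen{ga,h}B/B$. This proves (1).

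In (2) every derivation has the form $a\mapsto w(a-1)$. Flexibility then says that $V=C_V(h)(g-1)$, and comparing dimensions we get $V=C_V(h)$. Claim (3) follows from the inflation-restriction sequence, since $H^1(K,V)=0$. \qed

The next proposition is the heart of the paper. Its last step is Goldie's proof that a Noetherian domain satisfies the Ore condition.

\begin{prop}\label{flexible} Let $\Gamma=\gen{g,h}$ have finite rank, and let $p$ be a prime. There exists $m\geq1$ such that $h^m$ centralizes every flexible $\Fp\Gamma$-module.
\end{prop}

\pf Let $K=O_{p'}(\Gamma)$. A flexible module $V$ is the direct sum of the flexible modules $[V,K]$ and $C_V(K)$, and $h$ centralizes the first by Lemma \ref{linear}. A derivation into the second vanishes on $K$, so $C_V(K)$ is a flexible module for $\Gamma/K$. We may thus assume $K=1$. By Lemma \ref{structure} and Theorem \ref{known}(2), the ring $\Omega=\Fp[[\Gamma]]$ is then Noetherian on both sides. Its augmentation ideal is $I=(g-1)\Omega+(h-1)\Omega$.

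Let $J_0$ be the intersection of the annihilators of the flexible modules. A derivation $\delta:\Gamma\to V$ extends to a linear map on $\Omega$ such that $\delta(\xi\alpha)=\delta(\xi)\alpha$ for $\xi\in I$, $\alpha\in\Omega$. If $\delta(g)=v$ and $\delta(h)=0$, this map sends $(g-1)\alpha+(h-1)\beta$ to $v\alpha$. Consequently
\begin{equation}\label{fox}
(g-1)\alpha+(h-1)\beta=0\quad\Longrightarrow\quad\alpha\in J_0 .
\end{equation}

Let $J/J_0$ be the sum of all finite right ideals of $\Omega/J_0$. It is a two-sided ideal, and it is finite because $\Omega$ is right Noetherian. Thus $\Lambda=\Omega/J$ has no non-zero finite right ideal. By (\ref{fox}) the rule
$$\theta\big((g-1)\alpha+(h-1)\beta\big)=\alpha+J$$
defines a homomorphism of right $\Omega$-modules $\theta:I\to\Lambda$, and $\theta(IJ)=\theta(I)J=0$. Now $J$ is finitely generated as a \emph{left} ideal and $\Omega/I=\Fp$, so that $J/IJ$ is finite. It follows that $\theta(I\cap J)$ is a finite right ideal of $\Lambda$, hence zero. In other words, for $\alpha,\beta\in\Lambda$,
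\begin{equation}\label{free}
(g-1)\alpha+(h-1)\beta=0\ \text{ in }\Lambda\quad\Longrightarrow\quad\alpha=0 .
\end{equation}

Using (\ref{free}) and induction on $k$, an equality $\sum_{i=0}^k(g-1)^i(h-1)\beta_i=0$ in $\Lambda$ forces $(h-1)\beta_i=0$ for all $i$. If $h-1$ were non-zero in $\Lambda$, the right ideals $(g-1)^i(h-1)\Lambda$, $i\geq0$, would be non-zero and their sum would be direct. This is impossible in a right Noetherian ring, so $h-1\in J$. The positive powers of the image of $h$ in $\Omega/J_0$ thus lie in the finite set $1+J/J_0$, and $h^m-1\in J_0$ for some $m\geq 1$. \qed

\begin{prop}\label{periodic} Let $G$ be a countably based profinite group with Haar measure $\mu$, and let $h\in G$. If $\{g\in G\mid\rk\gen{g,h}<\infty\}$ has positive measure then, for every prime $p$, the element $h$ has finite order modulo $D_p(G)$.
\end{prop}

\pf The sets $Y_r=\{g\in G\mid\rk\gen{g,h}\leq r\}$ are closed, since rank is computed in finite quotients. Fix $r\geq 1$ with $\mu(Y_r)>0$, and assume the claim false.

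Given $k\geq1$ and an open normal subgroup $U$, there is a $p$-section $A/B$ with $A\leq U$ which is not centralized by $h^k$. For otherwise, if $A/B$ is any $p$-section, $h^{k|G:U|}$ centralizes both $A/(A\cap U)B$ and $(A\cap U)B/B\simeq (A\cap U)/(B\cap U)$, and its $p$-th power lies in $D_p(G)$. We can therefore choose $p$-sections $V_i=A_i/B_i$ such that $A_1\geq A_2\geq\cdots$, $\bigcap A_i=1$, and $h^{i!}$ does not centralize $V_i$.

By the martingale convergence theorem there is $g\in Y_r$ such that $\mu(Y_r\cap gA_i)/\mu(A_i)$ tends to $1$. Set $\Gamma=\gen{g,h}$ and take $m$ as in Proposition \ref{flexible}. When $i$ is large, more than half of the elements $v\in V_i$ have the form $aB_i$ with $ga\in Y_r$. These elements span $V_i$, and they satisfy $\dim R_v\leq r$ by Lemma \ref{linear}. Hence $W_i=\sum_{v\in V_i}R_v$ is a sum of submodules of dimension at most $r$, and it is centralized by $h^e$, where $e=|\mathrm{GL}(r,p)|$. The module $V_i/W_i$ is flexible, so it is centralized by $h^m$. Thus $h^{emp}$ centralizes $V_i$ for all large $i$, a contradiction. \qed

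We have all that is needed to answer Question 1.

\bigskip

{\bf Theorem A} \emph{Let $G$ be a finitely generated pro-$p$-group. Assume that, for each $h\in G$, the elements $g$ such that $\gen{g,h}$ has finite rank form a set of positive Haar measure. Then $G$ has finite rank.}

\pf Apply Lemma \ref{powerful} with $K_0=D_p(G)$. By Proposition \ref{periodic} the group $G/K_0$ is periodic, hence so is $G/K_3$. By Theorem \ref{known}(1) the powerful subgroup $K_3$ is open. It is then finitely generated, and so of finite rank. \qed

We turn to Question 2. Let $\X$ be the class of profinite groups whose two-generator subgroups have finite rank; it is closed under taking subgroups and quotients. We shall treat in turn pro-nilpotent groups, prosolvable groups and the general case. The first lemma is a variant of an argument of Milnor and Rosset (see \cite{rosset}).

\begin{lemma}\label{cyclic} Let $G\in\X$ be finitely generated, and $N$ a normal subgroup with $G/N$ abelian. Then $N$ is finitely generated. If $G/N$ is procyclic and all two-generator subgroups of $G$ have rank at most $r$, then $d(N)\leq r\,d(G)$.
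\end{lemma}

\pf By induction on $d(G/N)$ we may assume $G=N\gen h\neq1$. Then $G=\gen{x_1,\dots,x_d,h}$ with $d=d(G)$ and $x_i\in N$. The subgroup $N_0$ generated by the groups $N\cap\gen{x_i,h}$ is normalized by $h$, and contains the $x_i$ and $N\cap\gen h$. Hence $G=N_0\gen h$ and $N=N_0$, so that $d(N)\leq\sum_i\rk\gen{x_i,h}$. \qed

For large primes we need a bound that does not involve $p$.

\begin{lemma}\label{large} Let $P$ be a $d$-generator finite $p$-group whose two-generator subgroups have rank at most $r$. If $p\geq r$, then $\rk(P)$ is bounded in terms of $d$ and $r$ only.
\end{lemma}

\pf Put $P_0=P$ and $P_{j+1}=P_j^p$. If $h\in P$, each element of a $p$-section generates an $\gen h$-module of dimension at most $r$, and so it is annihilated by $(h-1)^p=h^p-1$. Thus $P_1\leq D_p(P)$, and $P_4$ is powerful by Lemma \ref{powerful}.

In a finite group of exponent $p$ and rank at most $r$, a maximal abelian normal subgroup is self-centralizing and has order at most $p^r$. Such a group has therefore order at most $p^n$, where $n=r(r+1)/2$. It follows that each $P_j/P_{j+1}$ is $n$-Engel. By Theorem \ref{known}(4), the number $k_j=\log_p|P_j:P_{j+1}|$ is bounded in terms of $d(P_j)$ and $r$, while Lemma \ref{cyclic} gives $d(P_{j+1})\leq r^{k_j}d(P_j)$. Since $\rk(P)\leq k_0+k_1+k_2+k_3+d(P_4)$, the claim follows. \qed

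\begin{prop}\label{pronilpotent} A finitely generated pro-nilpotent group $G\in\X$ has finite rank.
\end{prop}

\pf By Theorem A each Sylow subgroup $G_p$ has finite rank. Choose $g_p,h_p\in G_p$ with $\rk\gen{g_p,h_p}$ as large as possible. The elements $(g_p)$ and $(h_p)$ of $G=\prod G_p$ generate $\prod\gen{g_p,h_p}$, which has finite rank $r$. So, for every $p$, all two-generator subgroups of $G_p$ have rank at most $r$. By Lemma \ref{large} the ranks of the $G_p$ with $p\geq r$ are bounded, and $\rk(G)=\sup_p\rk(G_p)$ is finite. \qed

\begin{prop}\label{extension} Let $G\in\X$ be finitely generated, and $N$ a pro-nilpotent normal subgroup such that $G/N$ has finite rank. Then $G$ has finite rank.
\end{prop}

\pf By Proposition \ref{pronilpotent} it suffices to show that $N$ is finitely generated. Lemmas \ref{structure} and \ref{cyclic} provide a finitely generated subgroup containing $N$ and pro-nilpotent modulo $N$, so we may assume that $G/N$ is pro-nilpotent. Factoring out $\Phi(N)$, we may also assume that $N=\prod V_p$, where $V_p$ is an elementary abelian pro-$p$-group. We have to bound $\dim V_p$ independently of $p$.

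Fix $h\in G$, and let $N_k$ be the set of those $v\in N$ for which $\gen{v^{\gen h}}$ has rank at most $k$. These sets are closed, symmetric and cover $N$, and $N_kN_l\subseteq N_{k+l}$. By Baire's theorem one of them contains a coset of an open subgroup of $N$, and it follows that $N=N_{n(h)}$ for some $n(h)$. By Theorem \ref{known}(3) the Sylow subgroups of $G/N$ are products of boundedly many procyclic groups, so $G=N\gen{h_1}\cdots\gen{h_t}$ for suitable $h_i$. Hence each element of $V_p$ generates a $G$-module of dimension at most $n=n(h_1)\cdots n(h_t)$.

Let $d=d(G)$, and let $s$ be the rank of the largest pro-nilpotent quotient of $G$, which is finite by Proposition \ref{pronilpotent}. Fix $p$, factor out the $V_q$ with $q\neq p$, and write $V=V_p$. By the Schur--Zassenhaus theorem the $p'$-part of $G/V$ has the form $VQ/V$ for a $p'$-subgroup $Q$, and $G=VN_G(Q)$. Since $V=[V,Q]\times C_V(Q)$, the group $N_G(Q)$ is a complement to the normal subgroup $[V,Q]$. The components in $[V,Q]$ of $d$ generators of $G$ then generate $[V,Q]$ as a module, so $\dim[V,Q]\leq dn$. On the other hand $V/[V,Q]$ embeds in the pro-$p$ quotient $G/[V,Q]Q$. Therefore $\dim V\leq dn+s$. \qed

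The bound in Proposition \ref{periodic} depends on the prime. If we only ask about eigenvalues (taken in an algebraic closure of $\Fp$), all primes can be handled together.

\begin{prop}\label{eigen} Let $G\in\X$ and $h\in G$. There exists $n$ such that, for every prime $p$, the element $h$ has at most $n$ distinct eigenvalues on each $p$-section of $G$.
\end{prop}

\pf By Baire's theorem there are $r\geq1$, $g\in G$ and an open normal subgroup $U$ such that $\rk\gen{gu,h}\leq r$ for all $u\in U$. Set $\Gamma=\gen{g,h}$, take $T$ as in Lemma \ref{structure}, and put $E=T'$. Let $V=A/B$ be a $p$-section. On $A/(A\cap U)B$ the element $h$ has at most $|G:U|$ eigenvalues, so we may assume $A\leq U$. Then $\dim R_v\leq r$ for all $v\in V$, by Lemma \ref{linear}. We examine the composition factors $M=V_2/V_1$ of the $\Gamma$-module $V$.

Suppose that $M$ is not flexible. The elements $v\in V$ such that $R_v$ has no composition factor isomorphic to $M$ form a subspace. This subspace is proper, because $R_v+V_1=V_2$ for some $v\in V_2$. So $M$ occurs in $R_v$ for at least half of the $v\in V$. Averaging over $v$, we find that the dimensions of the distinct isomorphism types of such $M$ add up to at most $2r$. These factors contribute at most $2r$ eigenvalues.

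The factors centralized by $h$ or by $T$ contribute only $|\Gamma:T|$-th roots of unity.

In the remaining case $M$ is flexible, and neither $h$ nor $T$ centralizes it. By Lemma \ref{linear} we have $H^1(\Gamma,M)\neq0$, and the $p'$-part of $E$ centralizes $M$. Normal pro-$p$-subgroups centralize irreducible modules, so $E$ centralizes $M$, and the $p'$-part of the abelian group $T/E$ does not. Hence $H^1(\Gamma/E,M)=0$, and the inflation-restriction sequence gives $\mathrm{Hom}_\Gamma(E,M)\neq0$. Thus $M$ is a quotient of the module $E/E'E^p$, which has dimension at most $r$.

Altogether $h$ has at most $3r+|\Gamma:T|$ eigenvalues on $V$. \qed

To exploit this we use the familiar device of changing the characteristic, together with two classical theorems. By the Fong--Swan theorem (Theorem 38 of \cite{serre}), every absolutely irreducible modular representation of a finite solvable group lifts to characteristic zero. By Theorem B of Hall and Higman \cite{hh}, if $L$ is a finite solvable linear group in characteristic $q$ with $O_q(L)=1$, the minimal polynomial of an element of order $q^a$ has degree at least $q^a/2$.

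\begin{lemma}\label{hallhigman} Let $L$ be a finite solvable group, $V$ a faithful irreducible $\Fp L$-module, and $x\in L$ a $q$-element, where $q\neq p$. If $x$ has at most $n$ eigenvalues on $V$, then its order modulo $O_q(L)$ is at most $2n$.
\end{lemma}

\pf The absolutely irreducible constituents of $V$ are Galois conjugate, hence faithful. Lift one of them to characteristic zero. The lift is faithful and, as $x$ is a $p'$-element, $x$ has at most $n$ eigenvalues in it. Write this representation over the ring of integers of a sufficiently large finite extension of $\mathbb Q_q$, and reduce it modulo the maximal ideal. We obtain a module in characteristic $q$ which is annihilated by $(x-1)^n$, and whose kernel is a $q$-group. The direct sum of its composition factors is a faithful module for $L/O_q(L)$, to which the theorem of Hall and Higman applies. \qed

\begin{prop}\label{prosolvable} A finitely generated prosolvable group $G\in\X$ has finite rank.
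\end{prop}

\pf Let $K$ consist of the elements whose image in every finite quotient $L$ of $G$ lies in $F_3(L)$, the third term of the upper Fitting series. Then $K$ is a normal subgroup of $G$. Taking successive pro-nilpotent residuals, we see that it has a characteristic series of length three with pro-nilpotent factors.

Fix $h\in G$, take $n$ as in Proposition \ref{eigen}, and set $m=(2n)!$. Let $L$ be a finite quotient of $G$, $q$ a prime, and $x$ the $q$-part of the image of $h$ in $L$. Being a power of that image, $x$ has at most $n$ eigenvalues on each chief factor of $L$. By Lemma \ref{hallhigman}, the normal closure $X$ of $x^m$ induces a $q$-group on every chief factor of order prime to $q$. Hence $O^q(X)$ centralizes these factors, and it has a normal $p$-complement for every $p\neq q$. Intersecting these complements, we see that $O^q(X)$ is an extension of a $q$-group by a nilpotent group. So $x^m\in F_3(L)$.

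This shows that $h^m\in K$. Thus $G/K$ is periodic, hence finite, and three applications of Proposition \ref{extension} complete the proof. \qed

It remains to deal with the non-abelian chief factors. We need the theorem of Lucchini and Menegazzo \cite{lucchini}, that a finite non-cyclic group $L$ with a unique minimal normal subgroup $N$ satisfies $d(L)=\max\{2,d(L/N)\}$. We also need Gasch\"utz's lemma \cite{gaschutz}: if $L$ is finite and $d(L)\leq k$, every generating $k$-tuple of a quotient of $L$ lifts to a generating $k$-tuple of $L$.

\begin{prop}\label{virtually} A finitely generated group $G\in\X$ has an open prosolvable subgroup.
\end{prop}

\pf We may assume that $G$ is infinite. Choose open normal subgroups $G=G_0>G_1>\cdots$ with trivial intersection, such that each $N_i=G_i/G_{i+1}$ is a chief factor. Let $\mathcal I$ be the set of indices for which $N_i$ is non-abelian, and so a direct power of a non-abelian simple group $S_i$.

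We first show that the orders of the $S_i$ are bounded. Let $Z_m$ be the set of pairs $(g,h)$ such that no finite quotient of $\gen{g,h}$ has a non-abelian composition factor of order greater than $m$. These sets are closed and, by Lemma \ref{structure}, they cover $G\times G$. Hence some $Z_m$ contains $gU\times hU$, with $U$ open and normal. We have $G_i\leq U$ for all but finitely many $i$. Take such an $i\in\mathcal I$ and work modulo $G_{i+1}$. Let $N$ be the product of the simple factors of $N_i$ in one orbit of $\gen{g,h}$, and $L$ the group induced on $N$ by $N\gen{g,h}$. Then $N$ is the unique minimal normal subgroup of $L$, so $d(L)=2$, and $L$ is generated by the images of $ga$ and $hb$ for suitable $a,b\in G_i$. As $(ga,hb)\in Z_m$, we get $|S_i|\leq m$.

Let $e$ be a common multiple of the numbers $|\mathrm{Aut}(S_i)|$, and $\pi$ the set of its prime divisors. We claim that, for each $h\in G$, the cycles of $h$ on the simple factors of the $N_i$, $i\in\mathcal I$, have bounded length. The element $h$ is the product of its $\pi'$-part and of its $q$-parts for $q\in\pi$, and these finitely many elements commute. So we may assume that $h$ is either a $\pi'$-element or a $q$-element with $q\in\pi$. Then, for each $i\in\mathcal I$, $h$ normalizes a non-trivial Sylow subgroup $P_i/G_{i+1}$ of $N_i$. Indeed we can take a Sylow $q$-subgroup when $h$ is a $q$-element and $q$ divides $|S_i|$, and in the other cases the action is coprime. If the claim is false, there is an infinite set $\mathcal J\subseteq\mathcal I$ along which the cycle lengths are unbounded, and such that all the $P_i/G_{i+1}$, $i\in\mathcal J$, are $p$-groups for the same $p\in\pi$.

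The subgroup $H=\bigcap_{j\in\mathcal J}N_G(P_j)$ contains $h$. Let us check that
\begin{equation}\label{cover}
(H\cap P_i)G_{i+1}=P_i\qquad\text{for all } i\in\mathcal J .
\end{equation}
When $j\leq i$ we have $P_i\leq P_j$, so that $P_i$ normalizes $P_j$. If a subgroup $X$ contains $G_j$, the Frattini argument gives $X=N_X(P_j)G_j$, and $N_X(P_j)$ contains $G_{j+1}$. Start from $X=P_i$ and apply this to the elements $j>i$ of $\mathcal J$, in increasing order. We obtain a descending chain of subgroups of $P_i$, each mapping onto $P_i/G_{i+1}$, with intersection $H\cap P_i$. Now (\ref{cover}) follows by compactness.

By (\ref{cover}), the Frattini quotient $V_i$ of $P_i/G_{i+1}$ is isomorphic, as an $H$-module, to a $p$-section of $H$. Proposition \ref{periodic}, applied to $H$, shows that a fixed power $h^k$, $k\geq1$, centralizes all the $V_i$ with $i\in\mathcal J$. But $V_i$ is a direct sum of non-zero subspaces, one for each simple factor of $N_i$, and $h$ permutes them as it permutes the factors. The cycle lengths therefore divide $k$, and this contradiction proves the claim.

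Each $h\in G$ thus has a power $h^k$, $k\geq 1$, which normalizes all the simple factors of all the $N_i$, $i\in\mathcal I$. Then $h^{ke}$ belongs to $C=\bigcap_{i\in\mathcal I}C_G(N_i)$, and $C$ is open by Theorem \ref{known}(1). All the factors $(C\cap G_i)/(C\cap G_{i+1})$ are abelian, so $C$ is prosolvable. \qed

The answer to Question 2 follows at once.

\bigskip

{\bf Theorem B} \emph{A finitely generated profinite group has finite rank if and only if each of its two-generator subgroups has finite rank.}

\pf One implication is obvious. If $G\in\X$ is finitely generated, Proposition \ref{virtually} gives an open prosolvable subgroup. This is again finitely generated and in $\X$, so it has finite rank by Proposition \ref{prosolvable}. Hence $G$ has finite rank. \qed

We close with the application announced in the introduction.

\bigskip

{\bf Theorem C} \emph{Let $G$ be a compact Hausdorff group in which any two elements generate a nilpotent-by-finite subgroup. Then every finitely generated subgroup of $G$ is nilpotent-by-finite.}

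\pf The hypothesis passes to subgroups and quotients, so we may assume that $G$ is finitely generated. If $M$ is an abelian normal section of $G$ and $h\in G$, the subgroups $M_n=\{v\in M\mid v(h^{n!}-1)^n=0\}$ form an ascending chain with union $M$. By Baire's theorem one of them has finite index, and so $M=M_n$ for some $n$. That is, a positive power of $h$ acts unipotently on $M$.

Assume first that $G$ is profinite. Then $G\in\X$, and $G$ has finite rank by Theorem B. Passing to an open subgroup we may suppose that $G'$ is pro-nilpotent. Take a finite set of generators of $G$ and, for each of them, a positive power acting unipotently on $G'/G''$. Together with $G'$ these powers generate an open subgroup $T$, and $T/G''$ is nilpotent because their actions commute. By Hall's criterion (5.2.10 of \cite{robinson}), applied to the finite quotients, $T$ is pro-nilpotent. Write $T=\prod T_p$.

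By Baire's theorem there are $m\geq1$, elements $g,h\in T$ and an open normal subgroup $U$ of $T$ such that $\gen{a^m,b^m}$ is nilpotent of class at most $m$ for all $a\in gU$, $b\in hU$. For all but finitely many $p$ we have $T_p\leq U$ and $p\nmid m$. Projecting onto these $T_p$ we see that they are $m$-Engel, hence nilpotent of bounded class by Theorem \ref{known}(4). Each of the remaining $T_p$ is $p$-adic analytic, and any two elements of its Lie algebra generate a nilpotent subalgebra. By Engel's theorem this Lie algebra is nilpotent, so $T_p$ is nilpotent-by-finite. Therefore $G$ is nilpotent-by-finite.

In general let $G^\circ$ be the identity component of $G$. A non-abelian compact connected Lie group contains an abstract free group of rank two, so each Lie quotient of $G$ is a finite extension of a torus. In particular $G^\circ$ is abelian. Given $h\in G$, choose a positive power $h^k$ acting unipotently on $G^\circ$. On each of the above tori $h^k$ induces a unipotent automorphism of finite order, that is, the identity. Hence $h^k\in C=C_G(G^\circ)$. The profinite group $G/C$ is then finite by Theorem \ref{known}(1). Since $G^\circ$ is central in $C$, and $C/G^\circ$ is nilpotent-by-finite by the previous case, the theorem follows. \qed

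\end{document}
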